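\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}^{k-1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\SDP}{\mathrm{SDP}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\Rg}{\mathrm{Rg}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\osc}{\mathrm{osc}}
\newcommand{\cut}{\mathrm{cut}}
\newcommand{\sdp}{\mathrm{sdp}}
\newcommand{\val}{\mathrm{val}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\atanh}{atanh}
\DeclareMathOperator{\dv}{div}
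\def\<{\langle}
\def\>{\rangle}

\begin{document}

\title{Solving MaxCut and constraint satisfaction problems by Glauber dynamics\\ via a Grothendieck inequality at positive temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Simulated annealing is a standard heuristic for combinatorial optimization, but its Markov chains can take exponential time to mix and it has few worst-case guarantees. For constraint satisfaction problems, the best guarantees come from semidefinite programming (SDP).

We prove Grothendieck-type inequalities that compare every metastable state of a spin system with the SDP value. They imply that the ordinary Glauber dynamics of the Ising antiferromagnet, at a fixed temperature and from any initial state, approximates MaxCut within a factor $0.55-\eps$ on every regular graph after $O_\eps(n^2)$ updates. For large degree the factor tends to at least $5/8$, and no fixed temperature guarantees more than $2/3$. With spins of dimension $k$ the factor is $0.878-O(1/k)$.

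We then treat all constraint satisfaction problems. For each problem we construct a spin system over a finite alphabet whose Glauber dynamics attains, up to $\eps$, the approximation ratio of the basic SDP. Under the unique games conjecture no polynomial time algorithm does better. The noise is necessary: at zero temperature, no system of this form guarantees more than $1/2$ for MaxCut.
\end{abstract}

\section{Introduction}

One of the simplest ways to attack a discrete optimization problem is to treat its objective as an energy and update one variable at a time at positive temperature \cite{KGV}. The usual analysis of this method shows that the chain approaches its Gibbs measure. For NP-hard problems this cannot be expected in polynomial time at low temperature. The relevant question is therefore how good the states in which the chain gets trapped are.

Our benchmark is the semidefinite program
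\begin{equation}\tag{MC-SDP}\label{eq:sdp}
\SDP(A)=\max\big\{\<A,X\>:\ X\succeq 0,\ X_{ii}=1,\ i\in[n]\big\}.
\end{equation}
Goemans and Williamson \cite{GW} used it to approximate MaxCut within a factor $\alpha_*>0.878$, which is optimal under the unique games conjecture \cite{KKMO}. Raghavendra \cite{Rag} extended this picture to all constraint satisfaction problems (CSPs). For MaxCut, even beating the trivial factor $1/2$ is difficult. Linear programs of polynomial size cannot do it \cite{CLRS}. Spectral partitioning achieves $0.531$ \cite{Tre12}, later improved to $0.614$ \cite{Soto}, and it can be imitated by random walks \cite{KS}.

Burer and Monteiro \cite{BM} replace $X$ by $\sigma\sigma^\sT$, where $\sigma$ has $n$ unit rows in $\R^k$:
\begin{equation}\tag{$k$-Ncvx}\label{eq:ncvx}
\text{maximize}\quad f(\sigma)=\<\sigma,A\sigma\>\quad\text{over}\quad \sigma\in(\Sph)^n .
\end{equation}
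The case $k=1$ is the original discrete problem. Mei, Misiakiewicz, Montanari and Oliveira \cite{MMMO} proved that, for $k\ge2$, every local maximum satisfies
\begin{equation}\label{eq:mmmo}
f(\sigma)\ge \SDP(A)-\frac{\Rg(A)}{k-1},\qquad \Rg(A)=\SDP(A)+\SDP(-A).
\end{equation}
To reach this value their algorithm computes leading eigenvectors of the Hessian, as does the coordinate method of \cite{EOPV}. They observed that much simpler local updates work in experiments. Inequality \eqref{eq:mmmo} gives no information for $k\le2$.

For noisy local updates, Li and Erdogdu \cite{LE} proved convergence of Langevin dynamics on \eqref{eq:ncvx} when there are no spurious local maxima. The Metropolis chain is known to succeed for maximum matching \cite{SH} and for planted bisection \cite{JS}, and to fail for planted clique \cite{Jer} and for worst-case independent set \cite{CMRW}. The work closest to ours is that of Liu, Mohanty, Raghavendra, Rajaraman and Wu \cite{LMRRW}. They showed that a slowly mixing chain quickly becomes \emph{locally stationary}; see \cite{BCESZ} for the Langevin analogue. They applied this to independent sets in triangle-free graphs and to planted models with large signal. We know of no earlier worst-case guarantee for Glauber dynamics on MaxCut that exceeds $1/2$ by a margin independent of the degree.

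\subsection{Our contributions}

Consider Glauber dynamics for the Gibbs measure $\pi\propto e^{\beta f/2}$. After polynomially many updates, and up to an arbitrarily small error, we prove that
\begin{align}
\E f&\ge \SDP(A)-\frac{\Rg(A)}{k-1}-\frac{(k-1)n}{\beta} &&(k\ge2),\label{eq:intro1}\\
\E f&\ge \frac{\beta\,\SDP(A)-n}{\beta(3\beta-1)} &&(k=1,\ \|A\|_1\le1,\ \beta\ge1).\label{eq:intro2}
\end{align}
Nothing is assumed about mixing. Inequality \eqref{eq:intro1} extends \eqref{eq:mmmo} to positive temperature. Inequality \eqref{eq:intro2} has no counterpart at zero temperature. It shows that the textbook chain on cuts is a worst-case approximation algorithm for MaxCut on regular graphs, and its guarantee exceeds that of spectral partitioning when the degree is large (Theorem \ref{thm:maxcut}).

Theorem \ref{thm:csp} shows that Glauber dynamics over a finite alphabet matches the basic SDP on every CSP. The energy differs from the objective, as in non-oblivious local search \cite{KMSV}, but it has the same interaction graph. Proposition \ref{prop:limits} shows that greedy single-site updates cannot achieve this, whatever the alphabet and the energy.

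The main tool is a second order condition for locally stationary distributions (Lemma \ref{lem:stat}). We form a sum $F$ of functions that are each centered given all spins but one, and expand the inequality $\E F^2\ge0$. The cross terms play the role of the Hessian. At exact equilibrium this is a familiar device, which combines Callen's identities \cite{Callen} with positivity, as in \cite{Mermin,Cho}. We show that it survives under local stationarity, and we test it against an optimal SDP solution. For $k\ge2$ the test directions are those of \cite{MMMO}.

Our bounds require a number of updates of order $n^2$, so they do not compete in speed with nearly linear time SDP solvers such as \cite{LP}. We do not know whether $n\,\mathrm{polylog}(n)$ updates suffice, and we prove nothing about noiseless gradient ascent.

\subsection{Notations}

We write $\|A\|_1=\max_i\sum_j|A_{ij}|$, and $\|A\|_F$ for the Frobenius norm. Adding a diagonal matrix to $A$ shifts $f$ and $\SDP(A)$ by the same constant, so we assume $A_{ii}=0$. The letter $C$ denotes an absolute constant unless stated otherwise.

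A spin system consists of a space $\Sigma$, which is either finite or a product of spheres, and a continuous function $H:\Sigma^n\to\R$. Its Gibbs measure $\pi$ has density proportional to $e^H$ with respect to the uniform measure. We write $\E_i$ and $\Cov_i$ for the mean and covariance under $\pi$ conditionally on $\sigma_{-i}=(\sigma_j)_{j\ne i}$. Given a law $\nu$ on $\Sigma^n$, let $\nu^{(i)}$ be the law obtained by resampling $\sigma_i$ from $\pi(\,\cdot\mid\sigma_{-i})$. Finally, $\osc_i F$ is the largest change of $F$ caused by changing $\sigma_i$ alone.

\section{Main results}

The following quantity, a variant of the one in \cite{LMRRW}, measures how far a law is from being metastable.

\begin{definition}[Local stationarity]
For a law $\nu$ on $\Sigma^n$, let
\[
\cI(\nu)=\sum_{i=1}^n\KL\big(\nu\,\|\,\nu^{(i)}\big),\qquad \Delta(\nu)=n\cI(\nu)+\sqrt{n\cI(\nu)} .
\]
We call $\nu$ $\eps$-locally stationary if $\cI(\nu)\le\eps$.
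\end{definition}

Such a law can be almost singular with respect to $\pi$. For example, it can be $\pi$ restricted to one deep trap. In the next two theorems $\Sigma=\Sph$ and $H=\beta f/2$.

\begin{theorem}\label{thm:vector}
Let $k\ge2$ and $\beta>0$. For every symmetric $A$ and every law $\nu$,
\[
\E_\nu f\ge\SDP(A)-\frac{\Rg(A)}{k-1}-\frac{(k-1)n}{\beta}-\frac{C(\beta\|A\|_1+k)^2}{\beta}\,\Delta(\nu).
\]
\end{theorem}

\begin{theorem}\label{thm:ising}
Let $k=1$, let $A$ be symmetric with $\|A\|_1\le1$, and let $\nu$ be any law.
\begin{enumerate}
\item[$(a)$] If $\beta\ge1$, then $\displaystyle \E_\nu f\ge\frac{\beta\,\SDP(A)-n}{\beta(3\beta-1)}-C\Delta(\nu)$.
\item[$(b)$] If $\beta=2$, then $\displaystyle \E_\nu f\ge\frac{2\,\SDP(A)-n}{4}-C\|A\|_F^2-C\Delta(\nu)$.
\end{enumerate}
\end{theorem}

\subsection{Glauber dynamics}

All our guarantees concern the following algorithm.

\begin{center}
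\begin{tabular}{ll}
\hline
\multicolumn{2}{l}{\sc Glauber Dynamics}\\
\hline
\multicolumn{2}{l}{{\bf Input:} energy $H$; initial state with law $\nu_0$; horizon $T$.}\\
1: & Draw $\tau$ uniformly from $\{0,\dots,T-1\}$.\\
2: & Repeat $\tau$ times: pick $i\in[n]$ uniformly and resample $\sigma_i$ from $\pi(\,\cdot\mid\sigma_{-i})$.\\
3: & Return $\sigma$.\\
\hline
\end{tabular}
\end{center}

The next bound is the entropy argument of \cite{LMRRW}, in discrete time.

\begin{proposition}\label{prop:entropy}
The law $\nu$ of the output satisfies
\[
\cI(\nu)\le\frac nT\Big(\KL(\nu_0\,\|\,\mathrm{uniform})+\max H-\min H\Big).
\]
\end{proposition}

For finite $\Sigma$ the divergence on the right is at most $n\log|\Sigma|$, so the initial state is arbitrary. For Ising spins, the same bound with $2n/T$ in place of $n/T$ holds for the lazy Metropolis chain.

\begin{corollary}\label{cor:vector}
Let $\|A\|_1\le1$, $k\ge2$ and $\beta=k^2$. Start from the uniform measure and take $T\ge k^5n^2+k^8n$. Then the output satisfies $\E f\ge\SDP(A)-Cn/k$.
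\end{corollary}

\begin{proof}
We have $\max H-\min H\le k^2n$, so $\cI\le\min(k^{-3},nk^{-6})$ and $\Delta\le2nk^{-3}$. Apply Theorem \ref{thm:vector} with $\Rg(A)\le2n$.
\end{proof}

\subsection{Application to MaxCut}

Let $G$ have nonnegative edge weights, at most $w_{\max}$, and let all its weighted degrees equal $d$. Let $A_G$ be its weighted adjacency matrix and put $A=-A_G/d$. The fraction of the weight cut by $\sigma\in\{\pm1\}^n$, and its SDP upper bound, are
\[
\cut(\sigma)=\frac12+\frac{f(\sigma)}{2n},\qquad \sdp(G)=\frac12+\frac{\SDP(A)}{2n}.
\]
For $k=1$ and $\beta=2$ the dynamics is elementary. Pick a vertex and let $p$ be the weighted fraction of its neighbors on the left. Put it on the left with probability $1/(1+e^{8p-4})$, and on the right otherwise.

\begin{theorem}\label{thm:maxcut}
$(a)$ Let $k=1$, $\beta=2$, $\eps\in(0,1)$ and $T\ge n^2/\eps^2$. From any initial cut,
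\[
\E\,\cut(\sigma)\ge\frac{11}{20}\,\sdp(G)-C\eps
\qquad\text{and}\qquad
\E\,\cut(\sigma)\ge\frac58\,\sdp(G)-C\eps-C\,\frac{w_{\max}}d .
\]
$(b)$ In the setting of Corollary \ref{cor:vector}, hyperplane rounding of the output gives a cut of expected value at least $\alpha_*\sdp(G)-C/k$.
\end{theorem}

Since the initial cut is arbitrary, the guarantee in $(a)$ applies to each successive block of $T$ steps. Keeping the best cut seen therefore turns it into a high probability statement.

An irregular graph can be handled by the reduction of \cite{Tre01}. Replace vertex $i$ by $L\deg(i)$ copies. For each edge $ij$, join every copy of $i$ to every copy of $j$ with weight $1/(L\deg(i)\deg(j))$. The new graph has $d=1$ and $w_{\max}\le1/L$. Choosing a random copy of each vertex maps its cuts to cuts of the original graph with the same expected value, and the two optima agree.

The next result shows that noise is needed to pass $1/2$, and that Ising spins at a fixed temperature do not reach $\alpha_*$.

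\begin{proposition}\label{prop:limits}
$(a)$ Let $\Sigma$ be finite, let $h:\Sigma^2\to\R$ be symmetric, and let $H=\sum_{ij\in E}h(\sigma_i,\sigma_j)$. For every $d$ there are a $d$-regular bipartite graph and a configuration that no single-site change improves, with the following property. Any map from $\Sigma$ to laws on $\{\pm1\}$, applied independently at each vertex, gives an expected cut of at most $\frac12+\frac1{2d}$.

$(b)$ Let $k=1$ and $\beta\ge0$. There is $c>0$ such that, for all large $n$ divisible by $4$, there are a bipartite graph with $d=1$ and $w_{\max}\le4/n$, and an initial cut, with the following property. With probability at least $1-e^{-cn}$, the dynamics keeps $\cut(\sigma)\le2/3$ for $e^{cn}$ steps.
\end{proposition}

\subsection{$\mathbb Z_2$ synchronization}

Let $A=(\lambda/n)uu^\sT+W$, where $u\in\{\pm1\}^n$ and $W$ is a GOE matrix with off-diagonal variance $1/n$. It was shown in \cite{MMMO} that, for $\lambda>1$ and large $k$, all local maxima correlate with $u$. Glauber dynamics reaches the same threshold. For Ising spins, see \cite{LMRRW,RW}.

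\begin{corollary}\label{cor:sync}
For every $\lambda>1$ there are $k,\beta,K$ and $\eps>0$ such that the following holds with probability tending to one over $W$. From a uniform start and with $T\ge Kn^3$, the output satisfies $\E\|\sigma^\sT u\|_2^2\ge\eps n^2$.
\end{corollary}

\subsection{Constraint satisfaction problems}

Fix a finite family $\cP$ of nonzero payoffs $P:[q]^r\to[0,1]$. An instance is a collection of constraints $c$. Each has a weight $w_c\ge0$, a payoff $P_c\in\cP$, and an $r$-tuple of distinct variables in $[n]$. The goal is to maximize $\val(x)=\sum_cw_cP_c(x_c)$ over $x\in[q]^n$, and we denote the maximum by $\OPT$.

For $y\in[q]^r$, let $\chi(y)\in\{\pm1\}^{1+rq}$ have first entry $1$ and further entries $2\cdot\mathbf 1\{y_l=a\}-1$, for $l\in[r]$ and $a\in[q]$. For a measure $\mu$ on $[q]^r$, let $M(\mu)=\sum_y\mu(y)\chi(y)\chi(y)^\sT$. The basic SDP \cite{Rag,RS} chooses unit vectors $v_0$ and $v_{ia}$, for $i\in[n]$ and $a\in[q]$, together with probability measures $\mu_c$. Writing $X_c$ for the Gram matrix of $v_0$ and the vectors of the variables in $c$, it is
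\[
\SDP=\max\Big\{\sum_cw_c\,\E_{\mu_c}P_c:\ X_c=M(\mu_c)\text{ for all }c\Big\}.
\]
Let $\alpha(\cP)$ be the infimum of $\OPT/\SDP$ over all instances. Under the unique games conjecture, it is NP-hard to approximate $\OPT$ within any better ratio \cite{Rag}. We call an instance \emph{balanced} if $\sum_{c\ni i}w_c\le1$ for every $i$.

\begin{theorem}\label{thm:csp}
For every $\cP$ and $\eps>0$ there are a finite set $\Sigma$, functions $h_P:\Sigma^r\to\R$, a random map $R$ from $\Sigma$ to laws on $[q]$, and a constant $K$, with the following property.

Given a balanced instance, run Glauber dynamics for $H(\sigma)=\sum_cw_ch_{P_c}(\sigma_c)$ from any initial state, with $T\ge Kn^2$. Draw $R$, and then draw $x_i\sim R(\sigma_i)$ independently. Then
\[
\E\,\val(x)\ge\alpha(\cP)\,\SDP-\eps n .
\]
\end{theorem}

The alphabet, the temperature and the rounding do not depend on the instance. Balance is no restriction. Scale the weights so that the degrees $d_i=\sum_{c\ni i}w_c$ sum to $n$. Replace variable $i$ by $\lceil d_i\rceil$ copies, and spread each constraint evenly over the copies. The new instance is balanced, has at most $2n$ variables, and has the same optimum, which is of order $n$. Choosing random copies maps assignments back. Thus the theorem gives the ratio $\alpha(\cP)-O(\eps)$ on all instances.

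The rounding in the proof follows Raghavendra and Steurer \cite{RS}. A penalized vector form of the basic SDP was also used in \cite{Yau}, to design message passing algorithms.

\section{Proof of Theorems \ref{thm:vector} and \ref{thm:ising}}

\subsection{First and second order conditions}

We abbreviate $\cI=\cI(\nu)$ and $\Delta=\Delta(\nu)$, and assume that they are finite.

\begin{lemma}\label{lem:stat}
The following hold in any spin system.
\begin{enumerate}
\item[$(a)$] If $|\phi_i|\le M_i$ for all $i$, then $\big|\sum_i\E_\nu(\phi_i-\E_i\phi_i)\big|\le\big(2\cI\sum_iM_i^2\big)^{1/2}$.
\item[$(b)$] Let $F=\sum_i\xi_i$, where $\E_i\xi_i=0$, $|\xi_i|\le M_i$ and $\osc_iF\le M_i$. Then
\[
\sum_i\E_\nu\E_i(\xi_iF)\ge-\frac{\cI}2\sum_iM_i^2-\Big(2\cI\sum_iM_i^4\Big)^{1/2}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\delta_i(\sigma_{-i})$ be the $L^1$ distance between the conditional laws of $\sigma_i$ under $\nu$ and under $\pi$. Pinsker's inequality gives $\sum_i\E_\nu\delta_i^2\le2\cI$. Part $(a)$ follows from $|\E_\nu(\phi_i-\E_i\phi_i)|\le M_i\E_\nu\delta_i$ and Cauchy--Schwarz.

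For $(b)$, fix $\sigma$. As the $i$-th spin varies, $|\xi_iF|$ stays below $M_i(|F(\sigma)|+M_i)$. Hence
\[
\E_\nu(\xi_iF)\le\E_\nu\E_i(\xi_iF)+M_i\,\E_\nu\big[\delta_i(|F|+M_i)\big].
\]
Sum over $i$ and put $z=(\E_\nu F^2)^{1/2}$. By Cauchy--Schwarz,
\[
z^2\le\sum_i\E_\nu\E_i(\xi_iF)+z\Big(2\cI\sum_iM_i^2\Big)^{1/2}+\Big(2\cI\sum_iM_i^4\Big)^{1/2}.
\]
The claim follows from $z^2-bz\ge-b^2/4$.
\end{proof}

The function $F$ can be of order $n$, but the error it causes is absorbed by $\E_\nu F^2$. This is why a small constant value of $\cI$ suffices.

We will let $\xi_i$ and $M_i$ depend on auxiliary Gaussian variables. If $\E M_i^4\le M^4$ for all $i$, Jensen's inequality bounds the averaged error in $(b)$ by $CM^2\Delta$.

\subsection{Proof of Theorem \ref{thm:vector}}

Let $X^*=(\<v_i,v_j\>)_{i,j}$ be optimal for \eqref{eq:sdp}, with $v_i\in\R^n$, and write $X=\sigma\sigma^\sT$. Let $\Gamma\in\R^{k\times n}$ have independent $\mathsf N(0,1/k)$ entries. Set
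\[
g_i=\Gamma v_i,\qquad U_i=g_i-\<g_i,\sigma_i\>\sigma_i .
\]
Let $D_i$ denote differentiation along the vector field $U_i$ on the $i$-th sphere, and let $D=\sum_iD_i$. The divergence of $U_i$ is $-(k-1)\<g_i,\sigma_i\>$. Define
\[
\xi_i=D_iH+\dv U_i=\beta\<(A\sigma)_i,U_i\>-(k-1)\<g_i,\sigma_i\>,\qquad F=\sum_i\xi_i .
\]
By the divergence theorem, every smooth $\phi$ satisfies
\begin{equation}\label{eq:ibp}
\E_i(\xi_i\phi)=-\E_i(D_i\phi).
\end{equation}
In particular $\E_i\xi_i=0$.

Let $b=\beta\|A\|_1+k$ and $M_i=C\big(b|g_i|+\beta\sum_j|A_{ij}||g_j|\big)$. For $j\ne i$, the function $\xi_j$ depends on $\sigma_i$ only through $\beta A_{ij}\<\sigma_i,U_j\>$. Therefore $|\xi_i|\le M_i$, $\osc_iF\le M_i$ and $|D_iF|\le M_i^2$. Also $\E_\Gamma M_i^4\le Cb^4$.

Apply Lemma \ref{lem:stat}$(b)$, then \eqref{eq:ibp} with $\phi=F$, and then Lemma \ref{lem:stat}$(a)$ with $\phi_i=D_iF$. This gives $\E_\nu\E_\Gamma DF\le Cb^2\Delta$. Now $DF=\frac\beta2D^2f-(k-1)\sum_i|U_i|^2$ and $\E_\Gamma|U_i|^2=(k-1)/k$, so
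\begin{equation}\label{eq:second}
\frac\beta2\,\E_\nu\E_\Gamma D^2f\le\frac{(k-1)^2}k\,n+Cb^2\Delta .
\end{equation}

The rest is the computation of \cite{MMMO}. We have $D\sigma_i=U_i$ and $D^2\sigma_i=-|U_i|^2\sigma_i-\<g_i,\sigma_i\>U_i$, and the last term has mean zero. Moreover $\E_\Gamma\<U_i,U_j\>=X^*_{ij}(k-2+X_{ij}^2)/k$. Hence
\begin{equation}\label{eq:D2X}
\E_\Gamma D^2X_{ij}=\frac2k\Big[(k-2+X_{ij}^2)X^*_{ij}-(k-1)X_{ij}\Big].
\end{equation}
By the Schur product theorem, the matrix $(X_{ij}^2X^*_{ij})_{i,j}$ is feasible for \eqref{eq:sdp}. Its inner product with $A$ is therefore at least $-\SDP(-A)$, and
\[
\E_\Gamma D^2f\ge\frac{2(k-1)}k\Big[\SDP(A)-\frac{\Rg(A)}{k-1}-f\Big].
\]
Combining this with \eqref{eq:second} proves the theorem. \qed

\subsection{Proof of Theorem \ref{thm:ising}}

Let $X^*$ be optimal for \eqref{eq:sdp} and let $x\sim\mathsf N(0,X^*)$. Put
\[
h_i=\beta\sum_jA_{ij}\sigma_j,\qquad t_i=\tanh h_i,\qquad s_i=1-t_i^2,\qquad \eta_i=h_it_i .
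\]
None of these depends on $\sigma_i$, and $t_i^2\le\eta_i\le\beta$. Let $\partial_i\phi$ be half the difference between the values of $\phi$ at $\sigma_i=1$ and at $\sigma_i=-1$. Then $\E_i\sigma_i=t_i$ and $\Cov_i(\sigma_i,\phi)=s_i\partial_i\phi$. Since $\beta f=\sum_i\sigma_ih_i$, Lemma \ref{lem:stat}$(a)$ gives
\begin{equation}\label{eq:energy}
\E_\nu f\ge\frac1\beta\sum_i\E_\nu\eta_i-C\Delta .
\end{equation}

\paragraph{Part $(a)$.}
Take $\xi_i=x_i(\sigma_i-t_i)$ and $M_i=2|x_i|+2\beta\sum_j|A_{ij}||x_j|$. Fix $i,j$ with $A_{ij}\ne0$. Let $h^\pm$ and $\eta^\pm$ be the values of $h_j$ and $\eta_j$ at $\sigma_i=\pm1$. Then $\partial_it_j=\beta A_{ij}\kappa_{ij}$, where
\[
\kappa_{ij}=\frac{\tanh h^+-\tanh h^-}{h^+-h^-}=\frac{\sinh(h^+-h^-)}{h^+-h^-}\,\sech h^+\sech h^-\in\big[\sech h^+\sech h^-,\,1\big].
\]
Averaging Lemma \ref{lem:stat}$(b)$ over $x$, we obtain
\begin{equation}\label{eq:stab}
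\E_\nu\Big[\sum_is_i-\beta\sum_{i,j}A_{ij}X^*_{ij}\,s_i\kappa_{ij}\Big]\ge-C\beta^2\Delta .
\end{equation}

Since $1-\sech h=\tanh h\tanh(h/2)\le\frac12h\tanh h$, we have $1-\kappa_{ij}\le\frac12(\eta^++\eta^-)$. Each value of $\sigma_i$ has conditional probability at least $s_i/4$, so $\E_i\eta_j\ge\frac{s_i}4(\eta^++\eta^-)$. Thus
\[
0\le1-s_i\kappa_{ij}=t_i^2+s_i(1-\kappa_{ij})\le t_i^2+2\E_i\eta_j .
\]
Using $|X^*_{ij}|\le1$ and $\|A\|_1\le1$, we get
\[
\sum_{i,j}A_{ij}X^*_{ij}s_i\kappa_{ij}\ge\SDP(A)-\sum_it_i^2-2\sum_i\E_i\Big[\sum_j|A_{ij}|\eta_j\Big].
\]
By Lemma \ref{lem:stat}$(a)$, the $\nu$-mean of the last sum over $i$ is at most $\sum_j\E_\nu\eta_j+C\beta\Delta$. Substituting in \eqref{eq:stab} gives
\[
(\beta-1)\sum_i\E_\nu t_i^2+2\beta\sum_i\E_\nu\eta_i\ge\beta\,\SDP(A)-n-C\beta^2\Delta .
\]
The left side is at most $(3\beta-1)\sum_i\E_\nu\eta_i$. We conclude by \eqref{eq:energy}.

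\paragraph{Part $(b)$.}
Now $\beta=2$. Put $\psi_i=\min(2,1/s_i)$ and $y_i=\psi_is_i=\min(2s_i,1)$. Both are bounded Lipschitz functions of $h_i$. Take $\xi_i=x_i\psi_i(\sigma_i-t_i)$, for which $M_i=C(|x_i|+\sum_j|A_{ij}||x_j|)$ is admissible. Then $\E_i\xi_i^2=x_i^2y_i^2/s_i$. For $j\ne i$, the discrete product rule gives
\[
\E_i(\xi_i\xi_j)=x_ix_jy_i\,\partial_i\big[\psi_j(\sigma_j-t_j)\big]
=x_ix_jy_i\Big[-2A_{ij}y_j+(\sigma_j-t_j)\partial_i\psi_j+O(A_{ij}^2)\Big].
\]

After averaging over $x$, the middle terms sum to $\sum_j\phi_j$, where
\[
\phi_j=(\sigma_j-t_j)\sum_{i\ne j}X^*_{ij}\,y_i\,\partial_i\psi_j=O(1).
\]
The factor $\partial_i\psi_j$ does not depend on $\sigma_j$, and both $\partial_i\psi_j$ and $\partial_jy_i$ are $O(|A_{ij}|)$. Hence $\E_j\phi_j=O(\sum_iA_{ij}^2)$. The two parts of Lemma \ref{lem:stat} now give
\[
\E_\nu\Big[\sum_i\frac{y_i^2}{s_i}-2\sum_{i,j}A_{ij}X^*_{ij}y_iy_j\Big]\ge-C\|A\|_F^2-C\Delta .
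\]
Since $0\le1-y_iy_j\le(1-y_i)+(1-y_j)$, it follows that
\begin{equation}\label{eq:stab2}
\sum_i\E_\nu\Big[\frac{y_i^2}{s_i}+4(1-y_i)\Big]\ge2\,\SDP(A)-C\|A\|_F^2-C\Delta .
\end{equation}

We claim that the bracket is at most $1+2\eta_i$. Put $z=t_i^2$, so that $\eta_i=z+z^2/3+z^3/5+\cdots$. If $z\le1/2$, the bracket equals $1/(1-z)\le1+2z$. If $z\ge1/2$, it equals $4z$. In this case the tangent line at $z=5/6$ gives
\[
\frac{z^2}3+\frac{z^3}5\ge\frac{35}{36}z-\frac{25}{54}\ge z-\frac12,
\]
so $4z\le1+2\eta_i$. This proves the claim. Together with \eqref{eq:stab2} and \eqref{eq:energy}, it proves $(b)$. \qed

\section{Other proofs}

\subsection{Proof of Proposition \ref{prop:entropy}}

Let $\nu_t$ be the law after $t$ updates. The chain rule gives $\KL(\nu_t\|\pi)=\KL(\nu_t\|\nu_t^{(i)})+\KL(\nu_t^{(i)}\|\pi)$. Since $\nu_{t+1}=\frac1n\sum_i\nu_t^{(i)}$, convexity yields
\[
\KL(\nu_{t+1}\|\pi)\le\KL(\nu_t\|\pi)-\cI(\nu_t)/n .
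\]
Sum over $t<T$. The functional $\cI$ is convex because $\KL$ is jointly convex, so $\cI(\nu)\le n\,\KL(\nu_0\|\pi)/T$. Finally, the density of $\pi$ is at least $e^{\min H-\max H}$.

For Ising spins, a lazy Metropolis step at $i$ resamples $\sigma_i$ with a probability in $[1/2,1]$ that depends only on $\sigma_{-i}$, and otherwise does nothing. It is thus an equal mixture of the Glauber step and a kernel that preserves $\pi$. The decrease in divergence is therefore at least $\cI(\nu_t)/(2n)$. \qed

\subsection{Proof of Theorem \ref{thm:maxcut}}

Let $\rho=\SDP(A)/n\le1$, so that $\sdp(G)=(1+\rho)/2$. In part $(a)$, Proposition \ref{prop:entropy} gives $\cI\le3\eps^2$, and hence $\Delta\le C\eps n$. Also $\|A\|_F^2\le nw_{\max}/d$. Up to the stated errors, the two parts of Theorem \ref{thm:ising} bound the expected cut from below by
\[
\frac{9+2\rho}{20}\ge\frac{11}{20}\cdot\frac{1+\rho}2
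\qquad\text{and}\qquad
\frac{3+2\rho}8\ge\frac58\cdot\frac{1+\rho}2 .
\]
For $(b)$, hyperplane rounding of $\sigma$ has expected value at least $\alpha_*(\frac12+\frac{f(\sigma)}{2n})$ \cite{GW}. Apply Corollary \ref{cor:vector}. \qed

\subsection{Proof of Proposition \ref{prop:limits}}

$(a)$ Take a maximizer of $H$ on the complete graph $K_{d+1}$, and copy it to both sides of the bipartite double cover. Each vertex of the cover sees the same neighboring spins as its image, so no single-site change increases $H$. The expected rounded cut is the same on both graphs. On $K_{d+1}$ no cut exceeds $\frac12+\frac1{2d}$.

$(b)$ Take four groups $L_\pm,R_\pm$ of $n/4$ vertices each. Join each vertex of $L_a$ to each vertex of $R_b$ with weight $2(1+\theta ab)/n$, where $\theta\in[0,1]$. Flip the signs of the spins in $R_\pm$, and let $m\in[-1,1]^4$ be the vector of group averages. Then $f/n=\frac14m^\sT Jm$, where $J$ is symmetric and stochastic, with entry $(1+\theta ab)/2$ between $L_a$ and $R_b$. The Gibbs weight of $m$ is proportional to $\exp(\frac n4S(m)+O(\log n))$, where
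\[
S(m)=\frac\beta2m^\sT Jm-\sum_{l=1}^4\int_0^{m_l}\atanh y\,dy .
\]

We find a strict local maximum $m^*$ of $S$ at which $f/n<1/3$. For $\beta\le1$, take $\theta=0$ and $m^*=0$. For $\beta>1$, take $\mu^2$ slightly larger than $z=1-1/\beta$, and set $\theta=\atanh(\mu)/(\beta\mu)$. The point $m^*$ with value $\pm\mu$ on $L_\pm$ and $R_\pm$ is stationary. Its Hessian $\beta J-(1-\mu^2)^{-1}I$ is negative definite. There $f/n=\theta\mu^2$, which is arbitrarily close to
\[
(1-z)\sqrt z\,\atanh\sqrt z\le z-\tfrac23z^2-\tfrac2{15}z^3<\min(z,1/3).
\]
(The cubic has maximum $0.332\ldots$ on $[0,1]$.) In particular $\theta<1$.

Let $B$ be the event that $m$ lies in a small ball around $m^*$, on which $\cut\le2/3$. Let $\partial B$ be the set of states in $B$ with a neighbor outside $B$. Then $\pi(\partial B)\le e^{-c'n}\pi(B)$ for some $c'>0$. By stationarity of $\pi$, the chain started from $\pi(\,\cdot\mid B)$ leaves $B$ within $T$ steps with probability at most $Te^{-c'n}$. Some fixed initial state does at least as well. \qed

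\subsection{Proof of Corollary \ref{cor:sync}}

By \cite[Theorem 5]{MS}, there is $\gamma=\gamma(\lambda)>0$ such that $\SDP(A)\ge(2+\gamma)n$ with high probability. With high probability we also have $\|W\|_{\rm op}\le2+\gamma/4$, $\Rg(A)=O(n)$ and $\|A\|_1=O(\sqrt n)$. Choose $k$, and then $\beta$, so that the first two losses in Theorem \ref{thm:vector} total at most $\gamma n/4$.

Proposition \ref{prop:entropy} gives $n\cI=O(1/K)$. The last loss is $O(n\Delta)$, which is at most $\gamma n/4$ for large $K$. Thus $\E f\ge(2+\gamma/2)n$. Since $f\le\lambda\|\sigma^\sT u\|_2^2/n+n\|W\|_{\rm op}$, the claim holds with $\eps=\gamma/(4\lambda)$. \qed

\subsection{Proof of Theorem \ref{thm:csp}}

We prove the bound with error $O(\eps n)$, which suffices. Write $\alpha=\alpha(\cP)$, and note that $\sum_cw_c\le n$.

\paragraph{Step 1: The energy.}
For a symmetric matrix $Y$ of size $1+rq$, define
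\[
\Psi_P(Y)=\max_\mu\big\{\E_\mu P-\Lambda\|Y-M(\mu)\|_F\big\},
\]
where $\mu$ ranges over probability measures on $[q]^r$. This function is concave and Lipschitz. Lemma \ref{lem:robust} in the appendix provides $\Lambda=\Lambda(\eps,q,r)$ such that, for every instance and all unit vectors,
\begin{equation}\label{eq:robust}
\OPT\ge\alpha\sum_cw_c\big(\Psi_{P_c}(X_c)-\eps\big).
\end{equation}
By convolution, choose a smooth concave function $\Phi_P$ with $|\Phi_P-\Psi_P|\le\eps$.

A spin is a tuple $\sigma_i=(\sigma_{ia})_{a\in[q]}\in(\Sph)^q$, and we fix $\sigma_0=e_1$. Let $X$ be the Gram matrix of all these vectors. Set
\[
\Phi(\sigma)=\sum_cw_c\Phi_{P_c}(X_c),\qquad H=\beta\Phi .
\]
The alphabet $\Sigma$ is a finite subset of $(\Sph)^q$ whose uniform measure is within Wasserstein-1 distance $\delta$ of the continuous uniform measure. We will choose $k$, $\beta$, $\delta$ and $K$, in this order.

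\paragraph{Step 2: Second variation.}
Let $(v_j)$ be an optimal SDP solution with Gram matrix $X^*$, where $j$ ranges over $0$ and the pairs $ia$. Let $g_j=\Gamma v_j$, with $\Gamma$ as in the proof of Theorem \ref{thm:vector}. Regard $\sigma_0$ as a variable for the moment. Let $\cD_g$ denote differentiation along the fields $g_j-\<g_j,\sigma_j\>\sigma_j$, for all $j$ at once.

We have $\E_\Gamma(\cD_gX_{jl})^2\le4/k$. By \eqref{eq:D2X}, $\E_\Gamma\cD_g^2X_{jl}$ is within $6/k$ of $2(X^*_{jl}-X_{jl})$. The chain rule and concavity give
\begin{equation}\label{eq:csp1}
\begin{aligned}
\E_\Gamma\cD_g^2\Phi&\ge2\sum_cw_c\<\nabla\Phi_{P_c}(X_c),X^*_c-X_c\>-C_1n/k\\
&\ge2\big(\SDP-\eps n-\Phi(\sigma)\big)-C_1n/k .
\end{aligned}
\end{equation}
Here $C_1$ depends only on the functions $\Phi_P$, and we used $\Psi_{P_c}(X^*_c)\ge\E_{\mu_c}P_c$.

\paragraph{Step 3: Keeping $\sigma_0$ fixed.}
Let $\Omega=g_0e_1^\sT-e_1g_0^\sT$, and let $\mathcal R$ denote differentiation along the rotation $\sigma_j\mapsto e^{t\Omega}\sigma_j$ of all vectors. The field of $D=\cD_g-\mathcal R$ has zero component at $\sigma_0=e_1$, so $D$ acts on the spins alone.

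By rotation invariance $\mathcal R\Phi=0$. The function $\cD_g\Phi(\sigma)$ is linear in $g$, and it is invariant under rotating $g$ and $\sigma$ together. Hence $\mathcal R\cD_g\Phi=-\cD_{\Omega g}\Phi$, and
\begin{equation}\label{eq:csp2}
\E_\Gamma D^2\Phi=\E_\Gamma\cD_g^2\Phi+\cD_{\bar g}\Phi,\qquad \bar g_j=\E_\Gamma\Omega g_j=-(1-1/k)X^*_{0j}\,e_1 .
\end{equation}
The field of $\cD_{\bar g}$ also has zero component at $\sigma_0=e_1$.

\paragraph{Step 4: Local stationarity.}
Let $\nu$ be the law of the output. Rotation fields have zero divergence, so the function $F$ associated with $D$ is
\[
F=\beta D\Phi-(k-1)\sum_{i,a}\<g_{ia},\sigma_{ia}\>.
\]
Lemma \ref{lem:discrete} in the appendix is the finite-alphabet version of the argument that led to \eqref{eq:second}. Averaged over $\Gamma$, it gives $\E_\nu\E_\Gamma DF\le C_2(\delta n+\Delta)$. The constant $C_2$ depends on $k$ and $\beta$, but not on $\delta$ or on the instance. Since $\E_\Gamma|D\<g_{ia},\sigma_{ia}\>|\le3$,
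\[
\beta\,\E_\nu\E_\Gamma D^2\Phi\le3qkn+C_2(\delta n+\Delta).
\]
The first order bound of the same lemma, applied to $\cD_{\bar g}$, gives
\[
\beta\,|\E_\nu\cD_{\bar g}\Phi|\le qkn+C_2(\delta n+\Delta).
\]
Together with \eqref{eq:csp1} and \eqref{eq:csp2}, these imply
\[
\E_\nu\Phi\ge\SDP-\eps n-\frac{C_1n}{2k}-\frac{2qkn}\beta-\frac{C_2}\beta(\delta n+\Delta).
\]
Take $k\ge\max(2,C_1/\eps)$ and $\beta=qk/\eps$, and then take $\delta$ small. Proposition \ref{prop:entropy} gives $\cI=O(1/K)$ from any initial state, so $\Delta/n$ is small for large $K$. We obtain
\begin{equation}\label{eq:csp3}
\E_\nu\sum_cw_c\Psi_{P_c}(X_c)\ge\SDP-O(\eps n).
\end{equation}

\paragraph{Step 5: Rounding.}
For $z\in\Sigma^r$, let $\Psi_P(z)$ be the value of $\Psi_P$ at the Gram matrix of $e_1$ and the vectors in $z$. Extend $P$ multilinearly to $r$-tuples of laws on $[q]$. Fix an integer $N\ge r^2/\eps$.

Given a probability measure $\omega$ on $\cP\times\Sigma^r$, form an instance of total weight one on the variables $\Sigma\times[N]$, as follows. Draw $(P,z)\sim\omega$ and distinct uniform $l_1,\dots,l_r\in[N]$, and apply $P$ to $(z_1,l_1),\dots,(z_r,l_r)$. Give each variable the vectors of its first coordinate. By \eqref{eq:robust}, some assignment has value at least $\alpha(\E_\omega\Psi_P(z)-\eps)$.

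For each symbol of $\Sigma$, let $R$ return the empirical law of the labels of its $N$ copies. Dropping the requirement that $l_1,\dots,l_r$ be distinct changes the value by at most $r^2/N$. Hence
\[
\E_\omega P\big(R(z_1),\dots,R(z_r)\big)\ge\alpha\,\E_\omega\Psi_P(z)-2\eps .
\]
There are finitely many such maps $R$. By the minimax theorem, there is a random $R$ with
\[
\E_RP\big(R(z_1),\dots,R(z_r)\big)\ge\alpha\Psi_P(z)-2\eps\qquad\text{for all }(P,z).
\]
Apply this to every constraint and use \eqref{eq:csp3}. \qed

\appendix

\section{Some technical steps}

\subsection{Nearly feasible solutions of the basic SDP}

The following is a form of the robustness theorem of \cite{RS}.

\begin{lemma}\label{lem:robust}
If $\Lambda$ is large enough in terms of $\eps$, $q$ and $r$, then \eqref{eq:robust} holds for every instance and all unit vectors.
\end{lemma}

\begin{proof}
Assume $\eps<1$. Below, $o(1)$ refers to $\Lambda\to\infty$ and is uniform in the instance. Delete the constraints with $\Psi_{P_c}(X_c)\le0$. This cannot increase the left side of \eqref{eq:robust} or decrease the right side. Each remaining constraint has a law $\mu_c$ with $\|X_c-M(\mu_c)\|_F\le1/\Lambda$ and $\Psi_{P_c}(X_c)\le\E_{\mu_c}P_c$.

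For each variable $i$ that still occurs, the Gram matrix of $v_0,v_{i1},\dots,v_{iq}$ is within $o(1)$ of the moment matrix of a law on $[q]$. By compactness in $\R^{q+1}$, we can move the $v_{ia}$ by $o(1)$, keeping $v_0$ fixed, so that it equals the moment matrix of some law $p_i$. Let $X'$ be the new Gram matrix.

Put $u_{ia}=(v_0+v_{ia})/2$. Then $\sum_au_{ia}=v_0$, so $p_{ij}(a,b)=\<u_{ia},u_{jb}\>$ has marginals $p_i$ and $p_j$. Consider the signed measure on $[q]^r$
\[
\sum_{i<j}p_{ij}\otimes\mathsf u-(r-2)\sum_ip_i\otimes\mathsf u+\binom{r-1}2\mathsf u .
\]
Here $i,j$ range over the variables of $c$, and $\mathsf u$ is uniform on the remaining coordinates. This measure has the $p_i$ and $p_{ij}$ as its marginals. So $X'_c$ lies in the range of the linear map $M$. Using a fixed right inverse of $M$ on its range, write $X'_c=M(\mu'_c)$ with $\mu'_c=\mu_c+o(1)$.

Now mix $X'$, with weight $1-\eps/2$, with the moment matrix of a uniformly random assignment. For large $\Lambda$, the measures $(1-\eps/2)\mu'_c+(\eps/2)\mathsf u$ are nonnegative. We obtain a feasible solution of value at least $\sum_cw_c(\E_{\mu_c}P_c-\eps)$. The claim follows from $\OPT\ge\alpha\,\SDP$.
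\end{proof}

\subsection{Integration by parts on a finite alphabet}

We keep the setting of Step 1, with a balanced instance and $\delta\le1$. Consider vector fields
\[
W_{ia}=g_{ia}-\<g_{ia},\sigma_{ia}\>\sigma_{ia}-\Omega\sigma_{ia},
\]
where the $g_{ia}$ are fixed vectors and $\Omega$ is a fixed skew-symmetric matrix. Let $D_i$ denote differentiation along $W_i=(W_{ia})_a$, and let $D=\sum_iD_i$. Set $\xi_i=D_iH+\dv W_i$ and $F=\sum_i\xi_i$.

For $j\ne i$ let $w_{ij}=\sum_{c\ni i,j}w_c$, so that $\sum_jw_{ij}\le r$. Put
\[
m_i=\|\Omega\|_{\rm op}+\sum_a|g_{ia}|,\qquad \bar m_i=1+m_i+\sum_jw_{ij}m_j .
\]

\begin{lemma}\label{lem:discrete}
For every law $\nu$ on $\Sigma^n$, both $|\E_\nu F|$ and $\E_\nu DF$ are at most
\[
C_2\Big[(\delta+\cI)\sum_i\bar m_i^2+\Big(\cI\sum_i\bar m_i^4\Big)^{1/2}\Big],
\]
where $C_2$ depends only on $k$, $\beta$ and the functions $\Phi_P$.
\end{lemma}

\begin{proof}
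Implied constants have the same dependence as $C_2$. Let $\E_i,\Cov_i$ refer to the alphabet $\Sigma$, and let $\widetilde\E_i,\widetilde\Cov_i$ refer to continuous spins. All four are defined for every $\sigma_{-i}$ in the continuous space. Write $\Lip_i$ for the Lipschitz constant in $\sigma_i$. Since $\Lip_iH=O(1)$, the choice of $\Sigma$ gives
\begin{equation}\label{eq:quad}
|\E_i\phi-\widetilde\E_i\phi|=O(\delta\,\Lip_i\phi),\qquad
|\Cov_i(\phi,\psi)-\widetilde\Cov_i(\phi,\psi)|=O(\delta\,\Lip_i\phi\,\Lip_i\psi).
\end{equation}
The first three derivatives of each $\Phi_P$ are bounded on the set of Gram matrices. Hence $|\xi_i|$, $\Lip_i\xi_i$ and $\Lip_iF$ are $O(\bar m_i)$, while $|D_iF|$ and $\Lip_iD_iF$ are $O(\bar m_i^2)$.

Let $c_i=\E_i\xi_i$. Since $\widetilde\E_i\xi_i=0$, we have $c_i=O(\delta\bar m_i)$. Lemma \ref{lem:stat}$(a)$ now gives the bound on $|\E_\nu F|$.

Next, let $\partial$ be a derivative in a unit tangent direction at $\sigma_j$, with $j\ne i$. Then
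\[
\partial c_i=\E_i\partial\xi_i+\Cov_i(\xi_i,\partial H).
\]
The same expression with tildes equals $\partial\widetilde\E_i\xi_i=0$. We have $\Lip_i\partial\xi_i=O(w_{ij}m_i)$, $\Lip_i\xi_i=O(m_i)$ and $\Lip_i\partial H=O(w_{ij})$. So \eqref{eq:quad} gives $\partial c_i=O(\delta w_{ij}m_i)$. As $c_i$ does not depend on $\sigma_i$, it follows that $\Lip_i\sum_jc_j=O(\delta\bar m_i)$.

Put $\xi'_i=\xi_i-c_i$ and $F'=\sum_i\xi'_i$. These satisfy the hypotheses of Lemma \ref{lem:stat}$(b)$ with $M_i=O(\bar m_i)$. By \eqref{eq:quad}, and by \eqref{eq:ibp} for continuous spins,
\begin{align*}
\E_i(\xi'_iF')=\Cov_i(\xi_i,F')&=\widetilde\Cov_i(\xi_i,F)+O(\delta\bar m_i^2)\\
&=-\widetilde\E_iD_iF+O(\delta\bar m_i^2)=-\E_iD_iF+O(\delta\bar m_i^2).
\end{align*}
Lemma \ref{lem:stat}$(b)$ therefore bounds $\sum_i\E_\nu\E_iD_iF$ from above. Lemma \ref{lem:stat}$(a)$ with $\phi_i=D_iF$ completes the proof.
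\end{proof}

\end{document}
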